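\documentclass[reqno,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\WA}{\mathrm{WA}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{abstract}
We show that three root elements in a simple Lie group of higher rank suffice to generate a group without the approximation property, with no assumption of discreteness or arithmeticity. In particular, there is a residually torsion-free nilpotent linear group whose reduced $C^*$-algebra fails Grothendieck's approximation property. As an application, we determine which complex linear groups generated by root elements are weakly amenable and which have the approximation property.
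\end{abstract}

\title{Approximation properties and groups generated by root elements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A discrete group $G$ has the \emph{approximation property} (AP) of Haagerup and Kraus \cite{HK} if the constant function $1$ is a weak$^*$ limit of finitely supported functions in the space of Herz-Schur multipliers on $G$ (Section~\ref{sec:ap} has the details). If these functions can be chosen with norm at most $C<\infty$, then $G$ is \emph{weakly amenable} \cite{CH}, and the best $C$ is written $\Lambda_\WA(G)$. The AP of $G$ is equivalent to the operator approximation property of $C^*_r(G)$. It therefore implies that $C^*_r(G)$, as a Banach space, has Grothendieck's approximation property.

For Lie groups, these properties are read off from a Levi decomposition. The AP was characterized for connected Lie groups in \cite{HKdL}. Weak amenability was characterized in \cite{CDSW} when the Levi factor has finite center, and by Knudby \cite{K} for simply connected groups. The obstruction to the AP is the following.

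\begin{thm}[\cite{LdlS},\cite{HdL1},\cite{HdL2}]\label{thm:known}
A connected simple Lie group of real rank at least two does not have the AP, and neither does any of its lattices.
\end{thm}

Recently, de Laat \cite{dL} proved that $C^*_r(\SL(3,\Z))$ even fails Grothendieck's approximation property.

Much less is known about linear groups that are not lattices. They are always exact \cite{GHW}. To our knowledge, every linear group in the literature that fails the AP has been shown to do so by finding a higher rank lattice inside it. This is, for instance, the method of Knudby and Li \cite{KL} for simple Lie groups made discrete. One may ask whether such lattices are the only obstruction. In this article we show that they are not.

Let $G$ be a connected simple real Lie group with Lie algebra $\mf g$. Fix a maximal split abelian subalgebra, with restricted root system $\Sigma$ and root spaces $\mf g_\alpha$. A \emph{root element} with root $\alpha\in\Sigma$ is an element $\exp X$, where $0\neq X\in\mf g_\alpha$.

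\begin{thm}\label{thm:main}
Let $G$ be a connected simple Lie group of real rank at least two. There are roots $\alpha,\beta,\gamma\in\Sigma$ with the following property. Let $\Gamma$ be any subgroup of $G$ containing a root element for each of these three roots, and give $\Gamma$ the discrete topology.
\begin{enumerate}
\item $\Gamma$ has neither the AP nor the weak Haagerup property.
\item If $\Sigma$ is not of type $B_2$ or $BC_2$, then $C^*_r(\Gamma)$ fails Grothendieck's approximation property.
\end{enumerate}
\end{thm}

The three root elements are completely arbitrary. When they are generic, the group they generate is far from being a lattice. We write $e_{ij}(t)$ for the usual elementary matrices.

\begin{cor}\label{cor:example}
Let $t\in\R$ be transcendental, and let $\Gamma$ be the subgroup of $\SL(3,\R)$ generated by $e_{12}(t)$, $e_{23}(t)$ and $e_{31}(t)$.
\begin{itemize}
\item $\Gamma$ does not have the AP, and $C^*_r(\Gamma)$ fails Grothendieck's approximation property.
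\item $\Gamma$ is residually torsion-free nilpotent. In particular, it is bi-orderable, and each of its non-trivial finitely generated subgroups maps onto $\Z$.
\end{itemize}
\end{cor}

So this group contains no non-trivial group with property (T) and no irreducible lattice in a semisimple group of higher rank.

Combining Theorem~\ref{thm:main} with the criterion used in \cite{K}, we obtain a counterpart of the Lie group characterizations for a class of abstract linear groups. In a complex reductive group, root elements are taken with respect to a fixed maximal torus. In $\GL(d,\C)$ they are the elementary matrices.

\begin{thm}\label{thm:char}
Let $\Gamma$ be a countable subgroup of a connected complex reductive group, and suppose that $\Gamma$ is generated by root elements. Let $\mf h=\mf r\rtimes\mf s$ be a Levi decomposition of the Lie algebra of its Zariski closure, and let $\mf s_1,\ldots,\mf s_n$ be the simple ideals of $\mf s$.
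\begin{enumerate}
\item $\Gamma$ has the AP if and only if every $\mf s_i$ has rank one.
\item $\Gamma$ is weakly amenable if and only if every $\mf s_i$ has rank one and satisfies $[\mf s_i,\mf r]=0$. In that case, $\Lambda_\WA(\Gamma)=1$.
\end{enumerate}
If no $\mf s_i$ is of type $B_2$, and in particular if $\Gamma$ is generated by elementary matrices, then $\Gamma$ has the AP if and only if $C^*_r(\Gamma)$ has Grothendieck's approximation property.
\end{thm}

As in \cite{LdlS}, we disprove the AP by constructing a Cauchy sequence of probability measures. Products of averages over intervals in root groups were introduced by Oppenheim \cite{Op} to prove Banach property (T) for $\SL(3,\Z)$. They were developed further in \cite{dLdlS} and are the basis of \cite{dL}. Those arguments enlarge the intervals inside a fixed family of subgroups that is closed under commutators of non-opposite roots. In Corollary~\ref{cor:example}, however, every commutator raises the power of $t$.

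We argue differently. We show that a product of just three averages is almost invariant under many powers of the three generators. By taking commutators, it is then almost invariant under the whole support of a much longer product built from three \emph{new} root elements. We multiply by this new product on the left and repeat. The use of three subgroups that are pairwise almost orthogonal goes back to work on property (T) in \cite{DJ} and \cite{EJ}. The norm used for part (2) of Theorem~\ref{thm:main}, and the idea of estimating it by quadratic exponential sums on abelian cosets, are due to de Laat \cite{dL}.

We do not obtain a characterization for arbitrary linear groups. We also expect part (2) of Theorem~\ref{thm:main} to hold in types $B_2$ and $BC_2$, but our method does not give this.

\section{Approximation properties and almost invariant measures}\label{sec:ap}

Let $G$ be a discrete group. A function $u\colon G\to\C$ is a \emph{Herz-Schur multiplier} if
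$$
u(y^{-1}x)=\langle \xi(x),\eta(y)\rangle \qquad (x,y\in G)
$$
for some bounded maps $\xi,\eta$ from $G$ to a Hilbert space. Such functions form a Banach space $B_2(G)$ with norm $\inf\|\xi\|_\infty\|\eta\|_\infty$. For $f$ in the group algebra $\C[G]$, put
$$
\|f\|_Q=\sup\Big\{\Big|\sum_{g}f(g)u(g)\Big| : \|u\|_{B_2}\leq1\Big\}.
$$
The completion $Q(G)$ is a predual of $B_2(G)$, and this is the weak$^*$ topology in the definition of the AP. The group has the \emph{weak Haagerup property} \cite{K2} if $1$ is the pointwise limit of a net in $B_2(G)\cap c_0(G)$ that is bounded in $B_2(G)$. Such a net also converges weak$^*$.

We use a second norm, taken from \cite{dL}. Let $\lambda$ be the regular representation, let $A=C^*_r(G)$, and let $\tau_g\in A^*$ be the Fourier coefficient at $g$. Put
$$
\Delta(f)=\sum_g f(g)\,\tau_g\otimes\lambda(g)\in A^*\widehat\otimes A,
$$
and let $\|f\|_\Delta$ be the projective tensor norm of $\Delta(f)$. By Grothendieck's criterion \cite{G}, the space $A$ fails the approximation property if some element of $A^*\widehat\otimes A$ has non-zero trace but defines the zero operator on $A$.

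We identify $g\in G$ with its point mass in $\C[G]$. A \emph{measure} always means a finitely supported probability measure. Both norms are invariant under left and right translations, and both give $g$ norm one. Hence, for either norm,
\begin{align}\label{eq:basic}
\|f\|\leq\|f\|_1 \qquad\text{and}\qquad \|\mu f\nu\|\leq\|f\|
\end{align}
for all measures $\mu,\nu$. Moreover,
\begin{align}\label{eq:subadditive}
\|(gh-1)f\|\leq\|(g-1)f\|+\|(h-1)f\| \qquad (g,h\in G).
\end{align}

Part (a) of the next lemma is well known, and part (b) is contained in \cite[Lemma~3.2]{dL}.

\begin{lem}\label{lem:subgroup}
Let $f\in\C[G]$ be supported in a subgroup $H$.
\begin{itemize}
\item[(a)] If $H$ is amenable, then $\|f\|_Q\leq\|\lambda(f)\|$.
\item[(b)] If $H$ is abelian, then $\|f\|_\Delta\leq\|\lambda(f)\|=\sup_{\chi\in\widehat H}|\sum_h f(h)\chi(h)|$.
\end{itemize}
\end{lem}
\begin{proof}
(a) Let $u,\xi,\eta$ be as above, and let $F\subseteq H$ be finite. The matrix $[f(y^{-1}x)]_{x,y\in F}$ has norm at most $\|\lambda(f)\|$, so
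$$
\Big|\sum_h f(h)u(h)\frac{|Fh\cap F|}{|F|}\Big|
=\frac1{|F|}\Big|\sum_{x,y\in F}f(y^{-1}x)\langle\xi(x),\eta(y)\rangle\Big|
\leq\|\lambda(f)\|\,\|\xi\|_\infty\|\eta\|_\infty .
$$
Now let $F$ run through a F\o lner net.

(b) Let $\kappa$ be a finitely supported positive definite function on $H$ with $\kappa(1)=1$ and with no zeros on the support of $f$. Then
$$
\Delta(f)=\int_{\widehat H}\Big(\sum_h\kappa(h)\chi(h)\tau_h\Big)\otimes\lambda(\bar\chi f/\kappa)\,d\chi .
$$
The first tensor factor is a state, and the second has norm $\|\lambda(f/\kappa)\|$. Now let $\kappa\to1$ pointwise.
\end{proof}

The following criterion is the basis for Theorem~\ref{thm:main}.

\begin{prop}\label{prop:criterion}
Let $\omega_1,\omega_2,\ldots$ be measures on $G$ with $\|\omega_k\|_\infty\to0$.
\begin{itemize}
\item[(a)] If $\sum_k\|\omega_{k+1}\omega_k-\omega_k\|_Q<\infty$, then $G$ has neither the AP nor the weak Haagerup property.
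\item[(b)] If $\sum_k\|\omega_{k+1}\omega_k-\omega_k\|_\Delta<\infty$, then $C^*_r(G)$ fails Grothendieck's approximation property.
\end{itemize}
\end{prop}
\begin{proof}
Put $\nu_k=\omega_k\omega_{k-1}\cdots\omega_1$. By \eqref{eq:basic}, we have $\|\nu_{k+1}-\nu_k\|\leq\|\omega_{k+1}\omega_k-\omega_k\|$, so $(\nu_k)$ is a Cauchy sequence. Also,
$$
\|\nu_k\|_2^2\leq\|\nu_k\|_\infty\leq\|\omega_k\|_\infty\to0 .
$$

In case (a), the limit in $Q(G)$ is a weak$^*$ continuous functional on $B_2(G)$. It takes the value $1$ at the constant function $1$ and vanishes on $B_2(G)\cap c_0(G)$. Thus $1$ is not in the weak$^*$ closure of $B_2(G)\cap c_0(G)$.

In case (b), each $\Delta(\nu_k)$ has trace $1$. As an operator on $A$, it has norm at most $\|\nu_k\|_2$, because $\sum_g|\tau_g(a)|^2\leq\|a\|^2$. So the limit has trace $1$ and defines the zero operator.
\end{proof}

\section{Some nilpotent groups}\label{sec:nilpotent}

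For $g\in G$ and an integer $R\geq1$, let
$$
\mu(g,R)=\frac1R\sum_{i=0}^{R-1}g^i .
$$
Note that $\|(g^m-1)\mu(g,R)\|_1\leq2|m|/R$.

We call $(x,y)\in G^2$ a \emph{Heisenberg pair} if $yxy^{-1}=xw$ for some $w$ commuting with $x$ and $y$. We call it a \emph{quadratic pair} if there are $a,b\in G$ such that $x,a,b$ commute with each other and
$$
y^jxy^{-j}=x\,a^j\,b^{\binom j2}\qquad (j\in\Z).
$$
Heisenberg pairs are quadratic, and a quadratic pair generates a metabelian group. Both notions are preserved when $y$ is replaced by one of its powers.

Write $e(\theta)=e^{2\pi i\theta}$. We use Weyl's inequality in the following form (see e.g.\ \cite[Lemma~4.4]{GT}). There is an absolute constant $c$ such that, whenever $q\geq3$, $L\geq1$, $\theta,\theta'\in\R$ and
$$
\Big|\frac1L\sum_{l=1}^L e\Big(\theta\binom l2+\theta' l\Big)\Big|\geq\frac1q ,
$$
there is an integer $1\leq D\leq q^c$ with $\dist(D\theta,\Z)\leq q^c/L^2$. We take $c$ to be an integer with $c\geq20$.

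Throughout this section, $q\geq3$ is an integer and
$$
N=N(q)=(q^c)!\,.
$$
Thus $N\geq10^5q^{c+4}$, and $N$ is divisible by every positive integer up to $q^c$. Note also that $q^c\geq(12q)^3$.

The next two lemmas say that $\mu(x,R)\mu(y,S)$ is almost invariant under powers of $y^N$ acting on the \emph{left}.

\begin{lem}\label{lem:heisenberg}
Let $(x,y)$ be a Heisenberg pair and let $m\in N\Z$. If $S\leq R$ and $N|m|R\leq S^2$, then
$$
\|(y^m-1)\mu(x,R)\mu(y,S)\|_\Delta\leq 11/q .
$$
\end{lem}
\begin{proof}
We may assume $m\neq0$, and then $S\geq N|m|\geq N^2$. Since $y^mx^i=w^{mi}x^iy^m$, the element to be estimated is within $2|m|/S\leq1/q$ in $\ell^1$-norm of
$$
f=\frac1{RS}\sum_{i=0}^{R-1}\sum_{j=0}^{S-1}(w^{mi}-1)x^iy^j .
$$
Let $L=\lfloor S/q\rfloor\geq S/(2q)$. For $1\leq l\leq L$, replacing $(i,j)$ by $(i+l,j+l)$ in the summand changes $f$ by at most $8l/S\leq8/q$ in $\ell^1$-norm. Moreover, $x^ly^l=(xy)^lw^{-\binom l2}$. Averaging over $l$, we find that $f$ is within $8/q$ of the average over $i,j$ of the elements $x^if_iy^j$, where
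$$
f_i=\frac1L\sum_{l=1}^L\big(w^{m(i+l)}-1\big)(xy)^lw^{-\binom l2}.
$$
It remains to show that $\|f_i\|_\Delta\leq2/q$.

The element $f_i$ is supported in the abelian group generated by $xy$ and $w$, so Lemma~\ref{lem:subgroup}(b) applies. Let $\chi$ be a character of this group, with $\chi(w)=e(-\theta)$. Up to factors of modulus one, $\chi(f_i)$ is the difference of two averages of the kind appearing in Weyl's inequality, both with the same $\theta$. If both have modulus less than $1/q$, we are done. Otherwise $\dist(D\theta,\Z)\leq q^c/L^2$ for some $D\leq q^c$. As $D$ divides $m$ and $i+l\leq2R$, we get
$$
\big|\chi(w)^{m(i+l)}-1\big|\leq2\pi\cdot2R|m|\frac{q^c}{L^2}\leq\frac{16\pi q^{c+2}}{N}\leq\frac1q
$$
for all $l$. Hence $|\chi(f_i)|\leq1/q$.
\end{proof}

\begin{lem}\label{lem:quadratic}
Let $(x,y)$ be a quadratic pair, let $m\in N\Z$, and let $T\geq N$ be an integer. If $|m|\leq T$ and $R,S\geq T^5$, then
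$$
\|(y^m-1)\mu(x,R)\mu(y,S)\|_Q\leq4/\sqrt q .
$$
\end{lem}
\begin{proof}
Put $x_j=y^jxy^{-j}$, $Y=\mu(y,S)$, $L=T^2$ and
$$
f_j=\mu(x_{j+m},R)-\mu(x_j,R)=y^jf_0y^{-j}.
$$
The element to be estimated is within $2|m|/S\leq2/T^4$ of $f_0Y$ in $\ell^1$-norm. By Lemma~\ref{lem:subgroup}(a), it suffices to prove that $\|\lambda(Y^*f_0^*f_0Y)\|\leq10/q$.

For $0\leq j<L$ we have $\|y^{-j}Y-Y\|_1\leq2/T^3$. So $Y^*f_0^*f_0Y$ is within $16/T^3\leq1/q$ of $Y^*f_j^*f_jY$. We average over $j$. All the $f_j$ are supported in the abelian group $V$ generated by the conjugates of $x$ by powers of $y$. It therefore suffices to prove that
\begin{align}\label{eq:meansquare}
\frac1L\sum_{j=0}^{L-1}|\chi(f_j)|^2\leq\frac9q \qquad\text{for every }\chi\in\widehat V .
\end{align}

Fix $\chi$. There is a real polynomial $p$ of degree at most two with $\chi(x_j)=e(p(j))$ for all $j$. Then $\chi(f_j)=F(p(j+m))-F(p(j))$, where $F(\theta)=\frac1R\sum_{i=0}^{R-1}e(i\theta)$ satisfies
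\begin{align}\label{eq:dirichlet}
|F(\theta)|\leq\frac1{2R\dist(\theta,\Z)},\qquad |F(\theta)-F(\theta')|\leq\pi R\dist(\theta-\theta',\Z).
\end{align}
Put $\delta=q/R$, and let $J$ be the set of integers $j\in[-L,2L]$ with $\dist(p(j),\Z)\leq\delta$.

Suppose first that $|J|\leq L/q$. If neither $j$ nor $j+m$ lies in $J$, then $|\chi(f_j)|\leq1/q$. Hence the left side of \eqref{eq:meansquare} is at most $8/q+1/q^2$.

Suppose now that $|J|>L/q$, so that $|J|-2\geq L/(2q)$. The diameters of the $|J|-2$ triples of consecutive elements of $J$ add up to at most $6L$. So there are $j_1<j_2<j_3$ in $J$ with $j_3-j_1\leq12q$. The integer
$$
D=(j_2-j_1)(j_3-j_2)(j_3-j_1)
$$
satisfies $2\leq D\leq(12q)^3$, and therefore divides $m$. Write each of $p(j_1),p(j_2),p(j_3)$ as an integer plus an error of size at most $\delta$. Applying Lagrange interpolation to the integers and to the errors separately, we get $p=p_0+p_1$, where $Dp_0$ has integer coefficients and $|p_1|\leq27\delta L^2$ on $[-L,2L]$.

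We have $28\delta L^2\leq28q/T<1/D$. For $j\in J$, the number $p_0(j)\in\frac1D\Z$ is thus at distance less than $1/D$ from $\Z$, so it is an integer. Since $|p_1(j)|<1/2$, it follows that $|p_1|\leq\delta$ on all of $J$.

The first, the middle and the last element of $J$ are at least $L/(4q)$ apart. Interpolating at these three points gives
$$
|p_1'|\leq3\delta\cdot\frac{6L}{(L/4q)^2}=\frac{288q^2\delta}{L}\qquad\text{on }[-L,2L].
$$
As $D$ divides $m$, the number $p_0(j+m)-p_0(j)$ is an integer for every $j\in\Z$. By \eqref{eq:dirichlet}, for all $0\leq j<L$,
$$
|\chi(f_j)|\leq\pi R|m|\frac{288q^2\delta}{L}\leq\frac{288\pi q^3}{T}\leq\frac1q .
$$
This proves \eqref{eq:meansquare}.
\end{proof}

We call $(x,y,z)$ a \emph{Heisenberg triple} if $(x,y)$, $(x,z)$ and $(y,z)$ are Heisenberg pairs. \emph{Quadratic triples} are defined in the same way. The group generated by such a triple need not be amenable.

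\begin{prop}\label{prop:triple}
Suppose one of the following holds:
\begin{itemize}
\item $(x,y,z)$ is a Heisenberg triple, $\|\cdot\|=\|\cdot\|_\Delta$ and $r=7$;
\item $(x,y,z)$ is a quadratic triple, $\|\cdot\|=\|\cdot\|_Q$ and $r=55$.
\end{itemize}
Let $M\geq N$ be an integer and put $\omega=\mu(x,M^r)\mu(y,M^r)\mu(z,M^r)$. Then
$$
\|(g^{N^2l}-1)\omega\|\leq33/\sqrt q\qquad\text{for } g\in\{x,y,z\}\text{ and }|l|\leq M .
$$
\end{prop}
\begin{proof}
Put $\varepsilon=11/\sqrt q$. Let $s=5$ in the first case and $s=10$ in the second. For every pair $(g,h)$ of the relevant kind and every $m\in N\Z$, we have
\begin{align}
\|(h^m-1)\mu(g,M^r)\mu(h,M^r)\|&\leq\varepsilon\qquad\text{if }|m|\leq M^{s+1},\label{eq:long}\\
\|(h^m-1)\mu(g,M^r)\mu(h,M^s)\|&\leq\varepsilon\qquad\text{if }|m|\leq M^2.\label{eq:short}
\end{align}
In the first case this is Lemma~\ref{lem:heisenberg}. In the second it is Lemma~\ref{lem:quadratic}, with $T=M^{11}$ and $T=M^2$, respectively.

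For $g=x$, the norm in the statement is at most $2M^3/M^r\leq\varepsilon$. For $g=y$, it is at most $\varepsilon$ by \eqref{eq:long} and \eqref{eq:basic}. For $g=z$, consider
$$
\omega'=\mu(x,M^r)\,\mu(z^N,M^s)\,\mu(y,M^r)\,\mu(z,M^r).
$$
The inserted factor is an average of elements $z^m$ with $m\in N\Z$ and $|m|\leq M^{s+1}$. So \eqref{eq:long}, applied to $(y,z)$, gives $\|\omega'-\omega\|\leq\varepsilon$. Next, \eqref{eq:short}, applied to $(x,z^N)$ with $m=Nl$, gives $\|(z^{N^2l}-1)\omega'\|\leq\varepsilon$. Hence $\|(z^{N^2l}-1)\omega\|\leq3\varepsilon$.
\end{proof}

\section{Groups generated by root elements}\label{sec:roots}

This section contains the proofs of Theorem~\ref{thm:main}, Corollary~\ref{cor:example} and Theorem~\ref{thm:char}. Let $G$ be as in Theorem~\ref{thm:main}. We begin by choosing the three roots.

\emph{Case A: $\Sigma$ is not of type $B_2$ or $BC_2$.} Either $\Sigma$ is of type $G_2$, or its diagram has a simple edge. So some plane meets $\Sigma$ in a system of type $A_2$ or $G_2$. Let $\alpha,\beta,\gamma$ be long roots of this system with $\alpha+\beta+\gamma=0$.

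\emph{Case B: $\Sigma$ is of type $B_2$ or $BC_2$.} In suitable coordinates, $\Sigma$ consists of $\pm2\epsilon_1$, $\pm2\epsilon_2$, $\pm\epsilon_1\pm\epsilon_2$, and possibly $\pm\epsilon_1,\pm\epsilon_2$. Let
$$
(\alpha,\beta,\gamma)=(2\epsilon_1,\ 2\epsilon_2,\ -\epsilon_1-\epsilon_2).
$$

A \emph{root triple} is a triple of root elements whose roots are $(\alpha,\beta,\gamma)$ or $(-\alpha,-\beta,-\gamma)$. A root element has infinite order, since it acts on $\mf g$ as a non-trivial unipotent map. Its non-zero powers are root elements with the same root.

We say that $h\in G$ is \emph{$C$-distorted} by a set $E\subseteq G$ if, for all integers $M\geq1$ and $|k|\leq M^2$, the power $h^k$ is a product of at most $C$ elements $g^l$ with $g\in E$ and $|l|\leq M$. In particular, $h$ lies in the group generated by $E$.

\begin{lem}\label{lem:roots}
Every root triple $(x,y,z)$ is a quadratic triple, and in Case~A it is a Heisenberg triple. Moreover, there is a root triple whose three entries are $576$-distorted by $\{x,y,z\}$.
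\end{lem}
\begin{proof}
We start with a general computation. Let $g=\exp X$ and $h=\exp Y$ be root elements with roots $\varphi$ and $\psi$. Put
$$
A=[Y,X]\in\mf g_{\varphi+\psi},\qquad B=\tfrac12[Y,A]\in\mf g_{\varphi+2\psi}.
$$
Suppose that $X,A,B$ commute with each other and that $[Y,B]=0$. Then
$$
g_j:=h^jgh^{-j}=\exp(X+jA+j^2B),
$$
so $(g,h)$ is a quadratic pair. It is a Heisenberg pair if $B=0$. Furthermore,
$$
\exp(2A)^{ij}=g_j^i\,g_{-j}^{-i},\qquad \exp(2B)^{ij}=g_{j+1}^i\,g_j^{-i}\,g_1^{-i}\,g_0^i .
$$
If $|i|,|j|\leq M$, each right side is a product of at most $12$ powers of $g$ and $h$ with exponents bounded by $M$. Every integer $|k|\leq M^2$ is a sum of two such products $ij$. Hence $\exp(2A)$ and $\exp(2B)$ are $24$-distorted by $\{g,h\}$.

The non-zero vector $Y$ belongs to an $\mf{sl}_2$-triple whose semisimple element is the coroot $\psi^\vee$ (see \cite[Proposition~6.52]{Kn}). So if $\langle\varphi,\psi^\vee\rangle=-n<0$, then $(\ad Y)^nX\neq0$. Thus $A\neq0$ when $n\geq1$, and $B\neq0$ when $n=2$.

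By symmetry, we may assume that $(x,y,z)$ has roots $(\alpha,\beta,\gamma)$.

In Case~A, let $\varphi,\psi$ be any two of these roots. Neither $2\varphi+\psi$ nor $\varphi+2\psi$ is a root, so the computation applies with $B=0$ and $n=1$. The root $\varphi+\psi$ is the negative of the third root. The three elements $\exp(2A)$ obtained from the three pairs form the required triple.

In Case~B, the elements $x$ and $y$ commute. The computation applies with $n=2$ to $(\varphi,\psi)=(2\epsilon_1,-\epsilon_1-\epsilon_2)$, because none of
$$
3\epsilon_1-\epsilon_2,\qquad 2\epsilon_1-2\epsilon_2,\qquad \epsilon_1-3\epsilon_2,\qquad -\epsilon_1-3\epsilon_2
$$
is a root. It applies equally to the images of this pair under the Weyl group. So $(x,z)$ and $(y,z)$ are quadratic pairs. From $(x,z)$ we get root elements $v$ and $y'$ with roots $\epsilon_1-\epsilon_2$ and $-2\epsilon_2$. From $(y,z)$ we get a root element $x'$ with root $-2\epsilon_1$. Finally, from $(y,v)$ we get a root element $z'$ with root $\epsilon_1+\epsilon_2$. Then $(x',y',z')$ is a root triple, and its entries are $24^2$-distorted by $\{x,y,z\}$.
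\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For part (1), use the norm $\|\cdot\|_Q$ and $r=55$. For part (2), where we are in Case~A, use $\|\cdot\|_\Delta$ and $r=7$.

For $k\geq1$, put $q_k=(k+1)^4$ and $N_k=N(q_k)$. Since $\log N_k$ grows at most polynomially in $k$, we can choose an integer $M_0$ so large that $M_k=M_0^{2^k}$ satisfies $M_k\geq N_k$ for all $k\geq1$.

We define root triples $(x_k,y_k,z_k)$ in $\Gamma$ recursively. The first exists by assumption. Given the $k$-th, raise its entries to the power $N_k^2$, and then apply Lemma~\ref{lem:roots} seven times in succession. The result is the next triple. Put
$$
\omega_k=\mu(x_k,M_k^r)\,\mu(y_k,M_k^r)\,\mu(z_k,M_k^r).
$$
As $x_k$ has infinite order, $\|\omega_k\|_\infty\leq M_k^{-r}\to0$.

We have $M_{k+1}^r=M_k^{2r}\leq M_k^{2^7}$. So, by construction, every $h$ in the support of $\omega_{k+1}$ is a product of at most $C=3\cdot576^7$ elements of the form $g^{N_k^2l}$, with $g\in\{x_k,y_k,z_k\}$ and $|l|\leq M_k$. Proposition~\ref{prop:triple} and \eqref{eq:subadditive} give $\|(h-1)\omega_k\|\leq33C/(k+1)^2$. Averaging over $h$, we obtain
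$$
\|\omega_{k+1}\omega_k-\omega_k\|\leq\frac{33C}{(k+1)^2}.
$$
This is summable, and Proposition~\ref{prop:criterion} completes the proof.
\end{proof}

\begin{rem}
Theorem~\ref{thm:main} applies to $\SL(3,\Z)$, to $\Sp(4,\Z)$, and to the preimage of $\Sp(4,\Z)$ in the universal cover of $\Sp(4,\R)$. We have thus also given one short proof of the three basic cases of Theorem~\ref{thm:known}, and of the failure of Grothendieck's approximation property proved in \cite{dL}.
\end{rem}

\begin{proof}[Proof of Corollary~\ref{cor:example}]
The three generators form a root triple as in Case~A, so the first assertion follows from Theorem~\ref{thm:main}.

For the second, identify $\Z[t]$ with a polynomial ring, and let $K_i$ be the kernel of reduction modulo $t^i$ on $\SL(3,\Z[t])$. Then $\Gamma\subseteq K_1$, $[K_1,K_i]\subseteq K_{i+1}$ and $\bigcap_iK_i=\{1\}$. The coefficient of $t^i$ embeds $K_i/K_{i+1}$ in the additive group $M_3(\Z)$. Hence each $K_1/K_i$ is torsion-free nilpotent. The stated consequences are standard properties of residually torsion-free nilpotent groups.
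\end{proof}

For Theorem~\ref{thm:char} we need some known facts. The AP passes to subgroups and is preserved by extensions \cite{HK}. Weak amenability passes to subgroups, and the class of groups with $\Lambda_\WA=1$ is closed under subgroups, finite direct products and quotients by finite normal subgroups \cite{CH}. This class contains the amenable groups and the discrete group $\SL(2,\C)$ (see \cite{KL}, which builds on \cite{GHW}). Finally, we use the following consequence of Ozawa's theorem \cite{Oz}.

\begin{prop}[{\cite[Theorem~5]{K}}]\label{prop:knudby}
Let a non-amenable discrete group $L$ act by automorphisms on an amenable discrete group $U$. Suppose there is a proper $L$-invariant subgroup $U_0$ of $U$ such that every element of $U\setminus U_0$ has amenable stabilizer in $L$. Then $U\rtimes L$ is not weakly amenable.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
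Let $\mf g$ be the Lie algebra of the ambient reductive group. Let $\Psi$ be the set of roots for which $\Gamma$ contains a root element. We first show that $\Psi$ is closed.

Suppose that $\exp X,\exp Y\in\Gamma$ are root elements with roots $\varphi,\psi$ and that $\varphi+\psi$ is a root. These two elements generate a unipotent group. By the Mal'cev correspondence \cite[Chapter~6]{S}, this group contains $\exp(m[X,Y])$ for some integer $m\geq1$. Since $[X,Y]\neq0$, we get $\varphi+\psi\in\Psi$.

The Zariski closure $H$ of $\Gamma$ is generated by the root groups with roots in $\Psi$. Put $\Psi_0=\Psi\cap(-\Psi)$. Since $\Psi$ is closed, a Levi decomposition of $\mf h$ is given by
$$
\mf s=\sum_{\varphi\in\Psi_0}\big(\mf g_\varphi+[\mf g_\varphi,\mf g_{-\varphi}]\big),\qquad \mf r=\sum_{\varphi\in\Psi\setminus\Psi_0}\mf g_\varphi
$$
(see \cite[Chapter~VIII, \S3]{B}). Levi factors are conjugate, so we may work with this one. Accordingly $H=R\rtimes S$, with $R$ unipotent and $S$ semisimple. Let $S_i$ be the connected subgroup with Lie algebra $\mf s_i$. Then $\Gamma\cap S_i$ contains a root element for every root of $\mf s_i$, and $\Gamma\cap R$ is Zariski dense in $R$.

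Assume first that some $\mf s_i$ has rank at least two. As a real Lie group, $S_i$ is simple, and its restricted root spaces are its complex root spaces. By Theorem~\ref{thm:main}, the group $\Gamma\cap S_i$ does not have the AP. So $\Gamma$ does not have the AP and is not weakly amenable. If $\mf s_i$ is not of type $B_2$, then $C^*_r(\Gamma\cap S_i)$ fails Grothendieck's approximation property. It is a complemented subspace of $C^*_r(\Gamma)$, which therefore fails this property too.

Assume from now on that every $\mf s_i$ has rank one. Then $H$ maps to $\PSL(2,\C)^n$ with solvable kernel. So $\Gamma$ is an extension of a weakly amenable group by an amenable normal subgroup, and it has the AP. This proves (1) and the last assertion of the theorem.

If $[\mf s,\mf r]=0$, then $H=R\times S$, where $R$ is nilpotent and $S$ is a quotient of $\SL(2,\C)^n$ by a finite central subgroup. Hence $\Lambda_\WA(\Gamma)=1$.

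Finally, suppose that $[\mf s_i,\mf r]\neq0$ for some $i$. Put $L=\Gamma\cap S_i$ and $U=\Gamma\cap R$, and let $U_0$ be the centralizer of $S_i$ in $U$. The group $L$ contains root elements with opposite roots. Sufficiently high powers of these generate a free group, so $L$ is not amenable. Since $U$ is Zariski dense in $R$, we have $U_0\neq U$. The stabilizer in $S_i$ of an element of $U\setminus U_0$ is a proper algebraic subgroup, and hence virtually solvable. By Proposition~\ref{prop:knudby}, the subgroup $U\rtimes L$ of $\Gamma$ is not weakly amenable. This proves (2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{B} N.~Bourbaki, \emph{Lie groups and Lie algebras, Chapters 7--9}, Springer, 2005.

\bibitem{CDSW} M.~Cowling, B.~Dorofaeff, A.~Seeger and J.~Wright, \emph{A family of singular oscillatory integral operators and failure of weak amenability}, Duke Math. J. \textbf{127} (2005).

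\bibitem{CH} M.~Cowling and U.~Haagerup, \emph{Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one}, Invent. Math. \textbf{96} (1989).

\bibitem{DJ} J.~Dymara and T.~Januszkiewicz, \emph{Cohomology of buildings and of their automorphism groups}, Invent. Math. \textbf{150} (2002).

\bibitem{EJ} M.~Ershov and A.~Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. \textbf{179} (2010).

\bibitem{GT} B.~Green and T.~Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. \textbf{175} (2012).

\bibitem{G} A.~Grothendieck, \emph{Produits tensoriels topologiques et espaces nucl\'eaires}, Mem. Amer. Math. Soc. \textbf{16} (1955).

\bibitem{GHW} E.~Guentner, N.~Higson and S.~Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. IH\'ES \textbf{101} (2005).

\bibitem{HKdL} U.~Haagerup, S.~Knudby and T.~de Laat, \emph{A complete characterization of connected Lie groups with the Approximation Property}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

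\bibitem{HK} U.~Haagerup and J.~Kraus, \emph{Approximation properties for group $C^*$-algebras and group von Neumann algebras}, Trans. Amer. Math. Soc. \textbf{344} (1994).

\bibitem{HdL1} U.~Haagerup and T.~de Laat, \emph{Simple Lie groups without the Approximation Property}, Duke Math. J. \textbf{162} (2013).

\bibitem{HdL2} U.~Haagerup and T.~de Laat, \emph{Simple Lie groups without the Approximation Property II}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\bibitem{Kn} A.~W.~Knapp, \emph{Lie groups beyond an introduction}, 2nd ed., Birkh\"auser, 2002.

\bibitem{K} S.~Knudby, \emph{Weak amenability and simply connected Lie groups}, arXiv version of May 2015.

\bibitem{K2} S.~Knudby, \emph{The weak Haagerup property}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\bibitem{KL} S.~Knudby and K.~Li, \emph{Approximation properties of simple Lie groups made discrete}, J. Lie Theory \textbf{25} (2015).

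\bibitem{dL} T.~de Laat, \emph{The reduced group $C^*$-algebra of $\SL_3(\Z)$ does not have the approximation property}, arXiv:2612.26699.

\bibitem{dLdlS} T.~de Laat and M.~de la Salle, \emph{Actions of higher rank groups on uniformly convex Banach spaces}, preprint, 2023.

\bibitem{LdlS} V.~Lafforgue and M.~de la Salle, \emph{Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. \textbf{160} (2011).

\bibitem{Op} I.~Oppenheim, \emph{Banach property (T) for $\SL_n(\Z)$ and its applications}, Invent. Math. \textbf{234} (2023).

\bibitem{Oz} N.~Ozawa, \emph{Examples of groups which are not weakly amenable}, Kyoto J. Math. \textbf{52} (2012).

\bibitem{S} D.~Segal, \emph{Polycyclic groups}, Cambridge University Press, 1983.

\end{thebibliography}

\end{document}
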